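# Entangled States with a Local Model for All Sequential Measurements: General and Two-Dimensional Analyses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be a bipartite quantum state whose second subsystem has dimension $d\ge2$, and let $\rho_\eta$ be the result of depolarizing that subsystem with visibility $\eta$. Every $\rho_\eta$ is separable when $\eta\le 1/(d+1)$, and some are entangled for each larger $\eta$. We show that there is an $\eta_d>1/(d+1)$ such that every $\rho_\eta$ with $\eta\le\eta_d$ has a local and causal hidden variable model for all finite sequences of generalized measurements. Hence, in every dimension, there are entangled Werner and isotropic states on a single copy of which no sequence of local measurements reveals nonlocality. This disproves the conjecture, examined by Teufel, Berndl, Dürr, Goldstein and Zanghì in 1997, that entanglement excludes such a model. The proof combines a contour integral estimate for the overlaps of a tilted Haar vector with a family of polytopes that can be split along any measurement. For $d=2$ one may take $\eta_2=0.3334$.

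## I. Introduction

Consider two observers, Alice and Bob, who share one copy of the state

$$\rho_\eta=(\mathrm{id}\otimes\Lambda_\eta)(\rho),\qquad \Lambda_\eta(F)=\eta F+(1-\eta)\frac{\operatorname{tr}F}{d}I,\tag{1}$$

where $\rho$ is a state on $\mathcal H_A\otimes\mathbb C^d$ and $0\le\eta\le1$. Each observer performs a measurement, records the outcome, receives a new setting, and measures the disturbed system again. This may be repeated any number of times. We ask whether shared randomness can reproduce the statistics if every outcome must be produced without knowledge of the other observer's data or of later settings. For separable states it can. The question is whether it can for any entangled state.

For one measurement per observer, the subject is well developed. Werner [1] gave entangled states a local model for projective measurements, and Barrett [2] did so for general positive operator-valued measures (POVMs). Related models and bounds appear in [3]–[6]. The exact range in which Werner states have a hidden state model for all POVMs was found for qubits in [7], [8], and very recently in every dimension in [9].

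These models need not survive a second measurement. Popescu [10] showed that some of Werner's states violate a Bell inequality after a local projection. Gisin [11] found two-qubit examples of this hidden nonlocality, and Hirsch et al. [12] found examples that are local for all single POVMs. Prompted by Popescu's example, Teufel et al. [13] studied the conjecture that entangled states have no local causal model. They exhibited states that either are nontrivial counterexamples or possess a more deeply hidden nonlocality, and left the alternative undecided. Gallego et al. [14] later developed the general framework of time-ordered local models.

The closest result known to us is that of Hirsch et al. [15]: certain entangled two-qubit Werner states remain local after any local filtering. There the model is chosen after the filter has been fixed. A causal model must instead use one distribution of hidden variables for all first measurements, and must remain usable after every possible history. To our knowledge, no such model for generalized measurements has been given for any entangled state.

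We construct one in every dimension. The analytic tool comes from the study of spiked Wishart eigenvectors by Dharmawansa, Dissanayake and Chen [16]. They obtain the law of an overlap under an exponentially tilted Haar measure from its moment generating function (m.g.f.). The m.g.f. variable is absorbed into the matrix argument of a unitary integral as a rank-one term, and that integral is reduced to a contour integral [17]. We use this device to bound, uniformly, the probability that a tilted vector is almost orthogonal to a given state. This is the event on which the natural linear model becomes negative.

The second ingredient is a causal way of removing that negativity. It rests on a set-valued map whose support function is convex in each of its two arguments. Separately convex functions are familiar from Burkholder [18] and from Aumann and Hart [19], and subadditive set-valued maps from Ioffe [20]. The use of a Haar vector as Bob's hidden state goes back to [1].

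Section II fixes the definitions. Section III derives the model in arbitrary dimension, and Section IV obtains a numerical value for qubits. Section V concludes. Two convexity arguments are given in the appendices.

## II. Preliminaries

We write $\mathcal D$ for the set of $d\times d$ density matrices. The symbols $\mathrm d\psi$ and $\mathrm dU$ denote the invariant probability measures on the unit sphere of $\mathbb C^d$ and on the unitary group. We put $z_+=\max(z,0)$.

**Definition 1.** A *history* of Alice is a finite string $h=(x_1,a_1,\dots,x_n,a_n)$ of settings and outcomes. Each setting specifies a quantum instrument with finitely many outcomes. The instrument may depend on the earlier history and may use local ancillas. The set of settings is arbitrary, so it may comprise all such instruments. Composing the operations along $h$ gives a positive operator $E_h$ on $\mathcal H_A$, with

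$$E_\varnothing=I,\qquad \sum_aE_{hxa}=E_h\quad\text{for all }h,x.\tag{2}$$

Bob's histories $h'$ and operators $E'_{h'}$ are defined in the same way.

**Definition 2** ([13], [14]). A state $\sigma$ is *sequentially local* if there are nonnegative random variables $A_h,A'_{h'}$ on one probability space such that

$$A_\varnothing=A'_\varnothing=1,\qquad \sum_aA_{hxa}=A_h,\qquad \sum_{a'}A'_{h'x'a'}=A'_{h'},\tag{3}$$

$$\operatorname{tr}\big[\sigma(E_h\otimes E'_{h'})\big]=\mathbb E\{A_hA'_{h'}\}\quad\text{for all }h,h'.\tag{4}$$

The model is a *hidden state model* if $A'_{h'}=\psi^\dagger E'_{h'}\psi$ for a random unit vector $\psi$.

After the history $h$, Alice answers the setting $x$ by $a$ with probability $A_{hxa}/A_h$. Thus (3) says that no outcome depends on a later setting. Adding independent uniform variables to the hidden variable makes the responses deterministic.

For real $t_1,\dots,t_k$, define

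$$e[t_1,\dots,t_k]=\frac1{2\pi\mathrm i}\oint\frac{e^\omega}{\prod_{j=1}^k(\omega-t_j)}\,\mathrm d\omega,$$

where the contour encloses every $t_j$. A block of $j$ zeros is written $0^j$.

**Theorem 1** ([17]; see [16, Theorem 1]). If the $d\times d$ Hermitian matrix $T$ has eigenvalues $t_1,\dots,t_d$, then

$$\Psi(T):=\int e^{\psi^\dagger T\psi}\,\mathrm d\psi=(d-1)!\;e[t_1,\dots,t_d].\tag{5}$$

Applied in dimension $k$, this shows that $e[t_1,\dots,t_k]$ is positive and nondecreasing in each argument. We also use two standard facts. For a unit vector $u$, the overlap $|u^\dagger\psi|^2$ has density $(d-1)(1-z)^{d-2}$ on $(0,1)$. Moreover,

$$\int\psi\psi^\dagger\,\mathrm d\psi=\frac Id,\qquad \int(\psi^\dagger F\psi)\,\psi\psi^\dagger\,\mathrm d\psi=\frac{F+(\operatorname{tr}F)I}{d(d+1)}.\tag{6}$$

**Definition 3.** Fix unit vectors $v_1,\dots,v_m\in\mathbb C^d$, an integer $1\le r\le m$, a continuous convex function $g:[0,1]\to[0,\infty)$, and continuous functions $w_1,\dots,w_m:\mathcal D\to(0,\infty)$. Put $z_k(F)=v_k^\dagger Fv_k$ and

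$$\Theta=\Big\{\theta\in[0,1]^m:\sum_k\theta_k\le r\Big\}.$$

For $F\in\mathcal D$, define the polytope

$$\mathcal B(F)=\Big\{\big(g(z_k(F))-\theta_kw_k(F)\big)_{k=1}^m:\ \theta\in\Theta\Big\}\subset\mathbb R^m,\tag{7}$$

and set $\mathcal B(tF)=t\mathcal B(F)$ for $t\ge0$. The family $\mathcal B$ is *divisible* if, for all positive semidefinite $F_1,\dots,F_n$,

$$\mathcal B(F_1+\dots+F_n)\subseteq\mathcal B(F_1)+\dots+\mathcal B(F_n).\tag{8}$$

**Lemma 1.** For $y\in[0,\infty)^m$ and a set $S$ of $r$ indices, let

$$f_{S,y}=\sum_{j\in S}y_jw_j-\sum_{l=1}^my_l\,g(z_l).\tag{9}$$

Suppose that $f_{S,y}$ is convex on a neighborhood of $F_0$ in $\mathcal D$ whenever $S$ indexes $r$ largest members of the list $(y_kw_k(F_0))_{k}$. Then $\mathcal B$ is divisible.

*Proof:* See Appendix A. ∎

## III. Sequential Local Models in Every Dimension

Write $\eta=(1+\varepsilon)/(d+1)$. By (6),

$$\Lambda_\eta(F)=\int\Big[(1+\varepsilon)d\,\psi^\dagger F\psi-\varepsilon\operatorname{tr}F\Big]\psi\psi^\dagger\,\mathrm d\psi.\tag{10}$$

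The bracket is linear in $F$, so it is additive over the outcomes of every measurement. For $\varepsilon>0$, however, it is negative where $\psi^\dagger F\psi$ is small. We shall add a term that restores positivity, contributes nothing to (10), and is still additive along every history.

### A. The M.G.F. of an Overlap under a Rank-One Tilt

For $s\ge0$, consider the symmetric kernel

$$K_s(u,\psi)=\frac{e^{s|u^\dagger\psi|^2}}{\Psi(suu^\dagger)}.$$

It is a probability density in $\psi$, invariant under the unitaries that preserve the line through $u$. Hence, for some $\delta$,

$$\int K_s(u,\psi)\,\psi\psi^\dagger\,\mathrm d\psi=(1-\delta)uu^\dagger+\delta\frac Id.\tag{11}$$

Here $\delta(d-1)/d$ is the tilted mean of $1-|u^\dagger\psi|^2$. For $s>0$, this variable has the gamma law of shape $d-1$ and rate $s$, conditioned to be at most one. Its mean is therefore at most $(d-1)/s$, and $0\le\delta\le d/s$.

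Next, let $t>s$ and $F\in\mathcal D$. The m.g.f. of $\psi^\dagger F\psi$ under the tilt is

$$\int K_s(u,\psi)\,e^{-t\psi^\dagger F\psi}\,\mathrm d\psi=\frac{\Psi(suu^\dagger-tF)}{\Psi(suu^\dagger)}.$$

It is convex in $F$, so it suffices to bound it for $F$ of rank one. The matrix $suu^\dagger-tF$ then has eigenvalues $\xi,-\zeta,0^{d-2}$, where $0\le\xi\le s$ and $\zeta=\xi+t-s$. Partial fractions under the contour integral give

$$e[\xi,-\zeta,0^{d-2}]=\frac{e[\xi,0^{d-2}]-e[-\zeta,0^{d-2}]}{\xi+\zeta}\le\frac{e[s,0^{d-2}]}{t-s}.$$

Writing $\omega=s+(\omega-s)$ and using $e[s,0^{d-1}]\ge1/(d-1)!$, we also have

$$e[s,0^{d-2}]=s\,e[s,0^{d-1}]+\frac1{(d-2)!}\le(s+d-1)\,e[s,0^{d-1}].$$

Together with (5), these inequalities prove the following lemma.

**Lemma 2.** For $s>0$, identity (11) holds with $0\le\delta\le d/s$. For $t>s\ge0$, every unit vector $u$ and every $F\in\mathcal D$,

$$\int K_s(u,\psi)\,e^{-t\psi^\dagger F\psi}\,\mathrm d\psi\le\frac{s+d-1}{t-s}.\tag{12}$$

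Taking $s=0$ and $t=1/L$, Markov's inequality gives, for a Haar vector $\psi$ and any $L>0$,

$$\Pr\{\psi^\dagger F\psi<L\}\le3dL.\tag{13}$$

### B. From a Divisible Family to a Local Model

Let $\mathcal B$ be divisible. Let $K(u,\psi)\ge0$ be a bounded Borel function of $|u^\dagger\psi|^2$ that satisfies (11) with $0\le\delta<1$. Suppose that there are positive constants $\alpha,C,\Gamma_1,\Gamma_2$ such that, for all $F\in\mathcal D$, $k$ and $u$,

$$g(z_k(F))-w_k(F)\ge\alpha-Cz_k(F),\tag{14}$$

$$\int K(u,\psi)\,g(\psi^\dagger F\psi)\,\mathrm d\psi\le\Gamma_1,\tag{15}$$

$$\frac rm\int\max_kw_k(U^\dagger FU)\,\mathrm dU\le\Gamma_2.\tag{16}$$

Suppose also that

$$\beta:=\frac{\Gamma_1+\delta\Gamma_2}{1-\delta}<\alpha,\qquad 0\le\varepsilon\le\frac{d(\alpha-\beta)}C.\tag{17}$$

Fix $\rho$ and put $F_h=\operatorname{tr}_A[(E_h\otimes I)\rho]$. These matrices are positive semidefinite. By (2), $\operatorname{tr}F_\varnothing=1$ and $\sum_aF_{hxa}=F_h$.

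The hidden variable is a pair $(U,k)$, and Bob's hidden state is $\psi=Uv_k$. Let $\mathbb E_0$ denote expectation when $U$ is Haar distributed and $k$ is independent and uniform on $\{1,\dots,m\}$. Under $\mathbb E_0$, the vector $\psi$ is Haar distributed. Note also that $z_k(U^\dagger FU)=\psi^\dagger F\psi$.

*Splitting along histories.* We choose Borel functions $b_h(U)\in\mathcal B(U^\dagger F_hU)$ such that

$$\sum_ab_{hxa}(U)=b_h(U)\quad\text{for all }h,x,U.\tag{18}$$

For $h=\varnothing$, take $\theta=0$ in (7). Given $b_h$ and a setting $x$, parametrize each $b_{hxa}(U)$ by a vector $\theta^{(a)}\in\Theta$. Condition (18) is an affine equation in $(\theta^{(a)})_a$, and it has a solution by (8). Take the solution of least Euclidean norm.

This choice is Borel in $U$. Indeed, it is the limit as $j\to\infty$ of the unique minimizer, over the product of the sets $\Theta$, of the squared norm plus $j$ times the squared residual in (18). Each such minimizer depends continuously on $(U,b_h(U))$.

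*Cancelling the first moment.* For a unit vector $u$, define

$$R_h(u)=\mathbb E_0\left\{\frac{K(u,\psi)-\delta}{1-\delta}\,b_{h,k}(U)\right\}.$$

By (6), (11) and the symmetry of $K$,

$$\int R_h(u)\,uu^\dagger\,\mathrm du=\mathbb E_0\{b_{h,k}(U)\,\psi\psi^\dagger\}.\tag{19}$$

The coordinates in (7) are at most $g(z_k)$, so (15) gives $\mathbb E_0\{K(u,\psi)b_{h,k}\}\le\Gamma_1\operatorname{tr}F_h$. Their sum is at least $-r\max_kw_k$, so (16) gives $-\mathbb E_0\{b_{h,k}\}\le\Gamma_2\operatorname{tr}F_h$. Therefore

$$R_h(u)\le\beta\operatorname{tr}F_h\quad\text{for all }u.\tag{20}$$

*The response functions.* Set

$$p_h(U,k)=(1+\varepsilon)d\,\psi^\dagger F_h\psi-\varepsilon\operatorname{tr}F_h+\frac dC\big(b_{h,k}(U)-R_h(\psi)\big).\tag{21}$$

From (14), (17) and (20),

$$p_h\ge\varepsilon d\,\psi^\dagger F_h\psi+\Big(\frac{d(\alpha-\beta)}C-\varepsilon\Big)\operatorname{tr}F_h\ge0.$$

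Formula (21) is linear in the pair $(F_h,b_h)$. Hence (18) implies $\sum_ap_{hxa}=p_h$, and in particular $p_h\le p_\varnothing$. Moreover, (10) and (19) give

$$\mathbb E_0\{p_h\,\psi\psi^\dagger\}=\Lambda_\eta(F_h).\tag{22}$$

Taking the trace shows that $\mathbb E_0\{p_\varnothing\}=1$. Give the hidden variable the density $p_\varnothing$. On the set $\{p_\varnothing>0\}$, put

$$A_h=p_h/p_\varnothing,\qquad A'_{h'}=\psi^\dagger E'_{h'}\psi.$$

Then (3) holds, and (22) yields

$$\mathbb E\{A_hA'_{h'}\}=\operatorname{tr}\big[\Lambda_\eta(F_h)E'_{h'}\big]=\operatorname{tr}\big[\rho_\eta(E_h\otimes E'_{h'})\big],$$

which is (4). Smaller visibilities $\eta'$ are also covered, because $\Lambda_{\eta'}=\Lambda_\eta\circ\Lambda_{\eta'/\eta}$ and $\rho$ was arbitrary. We have proved the following theorem.

**Theorem 2.** Let $\mathcal B$ be divisible, and let $K$ be a kernel as above. If (14)–(17) hold, then $\rho_\eta$ has a sequential hidden state model for every $\rho$ and every visibility $\eta\le(1+\varepsilon)/(d+1)$.

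### C. A Divisible Family

We need a coordinate $b_k$ that is at least one at $z_k=0$ and is nonpositive once $z_k$ exceeds a small multiple of a scale $\tau$. The price is that $b_k$ can be as negative as order $1/\tau$ after some histories. Lemma 2 permits a tilt $s$ of order $1/\tau$, and hence $\delta$ of order $\tau$. These two orders cancel in $\delta\Gamma_2$. The factor $r/m$ in (16), which reflects the constraint $\sum_k\theta_k\le r$, then makes that product small.

Take $r=d$, $m=120d^2$ and

$$v_k=d^{-1/2}\big(e^{2\pi\mathrm ijk/m}\big)_{j=0}^{d-1},\qquad k=1,\dots,m.$$

Any $d$ of these vectors are linearly independent, by the Vandermonde determinant. Consequently,

$$c:=\frac1d\min_{|S|=d}\lambda_{\min}\Big(\sum_{j\in S}v_jv_j^\dagger\Big)\in(0,1],$$

and

$$\max_{j\in S}z_j(F)\ge c\quad\text{whenever }|S|=d\text{ and }F\in\mathcal D.\tag{23}$$

Define the constants

$$\kappa=\frac{256}{c^2},\qquad Q=e^{2m\kappa},\qquad L=\frac1{3dmQ},\qquad \tau=\frac{cL}8,\tag{24}$$

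and the functions

$$g(z)=\frac12\Big(2-\frac z\tau\Big)_+^2,\qquad G_{jl}=\Big(z_j-\frac{z_l}L\Big)_+^2+\Big(z_j-\frac{2z_l}L\Big)_+^2,\qquad G_j=\sum_{l=1}^mG_{jl},$$

$$w_j=g(z_j)+\frac{z_j}\tau-1+\frac{e^{\kappa G_j}-1}\tau.\tag{25}$$

On $[0,1]$, the function $g(z)+z/\tau-1$ lies between $1/2$ and $1/\tau$. Also $0\le G_j\le2mz_j$. Hence

$$\frac12\le w_j\le\frac{e^{\kappa G_j}}\tau\le\frac Q\tau.\tag{26}$$

Appendix B shows that this family is divisible. We now verify (14)–(17) with $K=K_s$ and $s=1/(12\tau)$. By Lemma 2,

$$\delta\le12d\tau\le\frac1{2m}<\frac1{10}.$$

First, convexity of the exponential gives $e^{\kappa G_j}-1\le(Q-1)z_j$. Thus $g(z_j)-w_j\ge1-Qz_j/\tau$, which is (14) with $\alpha=1$ and $C=Q/\tau$.

Second, $g(z)\le2e^{-z/\tau}$. Applying (12) with $t=1/\tau$, we obtain

$$\int K_s(u,\psi)\,g(\psi^\dagger F\psi)\,\mathrm d\psi\le\frac{2\big(1+12\tau(d-1)\big)}{11}\le\frac15.$$

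So (15) holds with $\Gamma_1=1/5$.

Third, if $z_l\ge L$ for every $l$, then every $G_j$ vanishes and $w_j\le1/\tau$. By (13), this condition fails at $U^\dagger FU$ with probability at most $3dmL=1/Q$. It follows from (26) that the mean of $\max_kw_k(U^\dagger FU)$ is at most $2/\tau$. So (16) holds with $\Gamma_2=2d/(m\tau)$.

Finally, $\delta\Gamma_2\le24d^2/m=1/5$, whence $\beta\le(2/5)/(9/10)<1/2$. We may therefore take

$$\varepsilon_d=\frac{d\tau}{2Q}=\frac{c}{48\,m\,Q^2}>0.\tag{27}$$

Theorem 2 now gives our main result.

**Theorem 3.** Let $d\ge2$ and $\eta_d=(1+\varepsilon_d)/(d+1)$, with $\varepsilon_d$ as in (27). For every Hilbert space $\mathcal H_A$, every state $\rho$ on $\mathcal H_A\otimes\mathbb C^d$ and every $0\le\eta\le\eta_d$, the state $\rho_\eta$ is sequentially local. The model is a hidden state model, and it serves for histories of all lengths simultaneously.

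Let $\Phi$ be the maximally entangled state on $\mathbb C^d\otimes\mathbb C^d$, and let $\Pi$ be the normalized projector onto the antisymmetric subspace. Choosing $\rho=\Phi$ and $\rho=\Pi$ in (1) gives the isotropic and Werner states

$$\eta\Phi+(1-\eta)\frac I{d^2},\qquad \eta\Pi+(1-\eta)\frac I{d^2}.\tag{28}$$

Each is entangled exactly when $\eta>1/(d+1)$ [1], [21].

**Corollary 1.** For every $d\ge2$ and $1/(d+1)<\eta\le\eta_d$, both states in (28) are entangled and sequentially local. The states on $\mathbb C^d\otimes\mathbb C^d$ with these two properties form a set with nonempty interior.

*Proof:* Only the last assertion remains. For $\eta<\eta_d$, each state in (28) is the image of a full-rank state under the invertible linear map $\mathrm{id}\otimes\Lambda_{\eta_d}$. The same is then true of all nearby states, so Theorem 3 applies to them. The entangled states form an open set. ∎

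**Remark 1.** A transcript of finitely many rounds of local operations and classical communication determines a pair $(h,h')$. Reweighting the hidden variable by $A_hA'_{h'}$, and dividing later responses by $A_h$ and $A'_{h'}$, gives a model conditional on that transcript. The states of Corollary 1 therefore remain sequentially local after any such processing of one copy, with or without postselection. The restriction to one copy is essential, since sufficiently many copies of any entangled isotropic state violate a Bell inequality [22].

**Remark 2.** The order $1/d$ in Theorem 3 cannot be improved. Following Popescu [10], let both observers project the isotropic state onto the first two coordinates. This leaves a two-qubit isotropic state of visibility $\eta d/(\eta d+2-2\eta)$. Such a state has no hidden state model above visibility $1/2$, even for single projective measurements [4]. Hence no value above $2/(d+2)$ can replace $\eta_d$.

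## IV. The Two-Dimensional Case

The margin (27) is extremely small. For qubits we can do much better, because the vectors can be chosen so that at most one overlap $z_k$ is small. Piecewise linear functions then suffice.

Let $r=1$ and $m=12$, and let the Bloch vectors of $v_1,\dots,v_{12}$ be the vertices of a regular icosahedron. For $k\ne l$ we have $|v_k^\dagger v_l|^2\le(1+5^{-1/2})/2$. The least eigenvalue of $v_kv_k^\dagger+v_lv_l^\dagger$ is $1-|v_k^\dagger v_l|$, so

$$z_k+z_l>0.149\quad\text{on }\mathcal D.\tag{29}$$

Define

$$g(z)=(4-200z)_+,\qquad w_k=g(z_k)+200z_k-3+200\sum_{l\ne k}g(z_l).$$

The first three terms of $w_k$ add up to $\max(1,200z_k-3)\in[1,197]$.

To apply Lemma 1, suppose that $k$ maximizes $y_kw_k(F_0)$. We have

$$f_{\{k\},y}=y_k(200z_k-3)+\sum_{l\ne k}(200y_k-y_l)\,g(z_l).$$

The $l$th summand is affine near $F_0$ unless $z_l(F_0)=1/50$. In that case, (29) shows that $g(z_i(F_0))=0$ for every $i$. Then $w_l(F_0)=1$ and $w_k(F_0)\le197$, so maximality gives $y_l\le197y_k$. The summand is therefore convex, and the family is divisible.

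By (29), at most one $g(z_l)$ is positive. If its index differs from $k$, then $z_k>1/8$ and $200g(z_l)\le800\le6400z_k$. Thus (14) holds with $\alpha=3$ and $C=6600$.

For $d=2$ the overlap is uniform on $(0,1)$. Take

$$K(u,\psi)=25\cdot\mathbf 1\{|u^\dagger\psi|^2\ge24/25\}.$$

The mean overlap under this kernel is $49/50$, so (11) holds with $\delta=1/25$. By convexity in $F$,

$$\int g(\psi^\dagger F\psi)\,\mathrm d\psi\le\int_0^1g(z)\,\mathrm dz=\frac1{25}.$$

Hence (15) holds with $\Gamma_1=1$. Since $\max_kw_k\le197+200\sum_lg(z_l)$, condition (16) holds with $\Gamma_2=293/12$. Consequently,

$$\beta=\frac{593}{288}<2.1,\qquad \frac{d(\alpha-\beta)}C>\frac{1.8}{6600}>2\times10^{-4}.$$

Theorem 2 with $\varepsilon=2\times10^{-4}$ gives the following result.

**Theorem 4.** For $d=2$, Theorem 3 holds with $\eta_d$ replaced by $0.3334$. In particular, the two-qubit Werner state is entangled and sequentially local for $1/3<\eta\le0.3334$.

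**Remark 3.** This interval is shorter than the one obtained in [15] for a fixed filter followed by one measurement. On it, however, a single model covers every choice of filter and every continuation.

## V. Conclusions

Entanglement does not imply nonlocality under sequential measurements on a single copy. In every dimension there is a depolarizing channel that is not entanglement breaking, yet gives every bipartite input a local and causal model. The construction rests on the overlap estimate (12) and the splitting property (8).

We have not determined the largest visibility for which Theorem 3 holds. It is strictly greater than $1/(d+1)$ and at most $2/(d+2)$. Its exact value remains open, as does the corresponding threshold for local models that are not of hidden state form.

## Appendix A: Proof of Lemma 1

For $y\in[0,\infty)^m$, put $H_y=\max_{|S|=r}f_{S,y}$. The sets attaining the maximum at $F_0$ are those that index $r$ largest members of $(y_kw_k(F_0))_k$. By continuity, $H_y$ agrees near $F_0$ with the maximum over these sets alone. By hypothesis, $H_y$ is therefore locally convex. Restricting to line segments shows that it is convex on $\mathcal D$.

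Now write an arbitrary $y\in\mathbb R^m$ as $y^+-y^-$, the difference of its positive and negative parts. Since $w_k>0$, the maximum of $\sum_k\theta_ky_kw_k$ over $\Theta$ is the sum of the $r$ largest numbers $y_k^+w_k$. Hence

$$\max_{b\in\mathcal B(F)}\langle-y,b\rangle=H_{y^+}(F)+\sum_ly_l^-\,g(z_l(F)),$$

which is convex in $F\in\mathcal D$. Its positively homogeneous extension to the positive semidefinite cone is thus subadditive.

The support function of the left side of (8) is therefore at most that of the right side. Both sides are compact and convex, so (8) follows. ∎

## Appendix B: Divisibility of the Family (25)

We verify the hypothesis of Lemma 1. Fix $F_0\in\mathcal D$ and $y\in[0,\infty)^m$, and let $S$ index $d$ largest members of $(y_kw_k(F_0))_k$. By (23), we can choose $j\in S$ with $z_j(F_0)\ge c$. Put

$$q=e^{\kappa G_j(F_0)},\qquad Y=\frac{2y_jq}\tau.$$

For $l\notin S$, inequality (26) gives

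$$y_l\le2y_lw_l(F_0)\le2y_jw_j(F_0)\le Y.\tag{30}$$

Every $G_{il}$ is convex, and hence so is every $w_i-g(z_i)$. Substituting (25) into (9), we obtain

$$\begin{aligned}
f_{S,y}={}&\sum_{i\in S\setminus\{j\}}y_i\big(w_i-g(z_i)\big)+y_j\Big(\frac{z_j-1}\tau-1\Big)+\sum_{l=1}^m\big(Y-y_l\mathbf 1_{l\notin S}\big)g(z_l)\\
&+\frac{y_j}\tau\Big(e^{\kappa G_j}-\frac q2\,\kappa G_j\Big)+Y\sum_{l=1}^m\Big(\frac\kappa4G_{jl}-g(z_l)\Big).
\end{aligned}$$

The first line is convex by (30). The function $\xi\mapsto e^\xi-q\xi/2$ is convex and increasing near $\log q$, so its composition with $\kappa G_j$ is convex near $F_0$. It remains to show that each $\frac\kappa4G_{jl}-g(z_l)$ is convex near $F_0$.

If $z_l(F_0)>2\tau$, then $g(z_l)$ vanishes near $F_0$ and the claim is immediate.

Otherwise $2z_l(F_0)/L\le c/2<z_j(F_0)$, so both brackets in $G_{jl}$ are positive near $F_0$. Since $\kappa/4=L^2/\tau^2$, completing the square gives

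$$\frac\kappa4G_{jl}-g(z_l)=\frac{2L^2}{\tau^2}\Big(z_j-\frac{3z_l}{2L}\Big)^2+\Big(\frac{z_l^2}{2\tau^2}-g(z_l)\Big).$$

The first term is convex. The second is a continuously differentiable function of $z_l$, with second derivative $0$ below $2\tau$ and $\tau^{-2}$ above it, so it is convex as well. Lemma 1 therefore applies. ∎

## References

[1] R. F. Werner, "Quantum states with Einstein-Podolsky-Rosen correlations admitting a hidden-variable model," *Phys. Rev. A*, vol. 40, p. 4277, 1989.

[2] J. Barrett, "Nonsequential positive-operator-valued measurements on entangled mixed states do not always violate a Bell inequality," *Phys. Rev. A*, vol. 65, 042302, 2002.

[3] M. L. Almeida, S. Pironio, J. Barrett, G. Tóth, and A. Acín, "Noise robustness of the nonlocality of entangled quantum states," *Phys. Rev. Lett.*, vol. 99, 040403, 2007.

[4] H. M. Wiseman, S. J. Jones, and A. C. Doherty, "Steering, entanglement, nonlocality, and the Einstein-Podolsky-Rosen paradox," *Phys. Rev. Lett.*, vol. 98, 140402, 2007.

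[5] H. C. Nguyen and O. Gühne, "Some quantum measurements with three outcomes can reveal nonclassicality where all two-outcome measurements fail to do so," *Phys. Rev. Lett.*, vol. 125, 230402, 2020.

[6] M. Kotowski and M. Oszmaniec, "Pretty-good simulation of all quantum measurements by projective measurements," arXiv:2501.09339, 2025.

[7] Y. Zhang and E. Chitambar, "Exact steering bound for two-qubit Werner states," *Phys. Rev. Lett.*, vol. 132, 250201, 2024.

[8] M. J. Renner, "Compatibility of generalized noisy qubit measurements," *Phys. Rev. Lett.*, vol. 132, 250202, 2024.

[9] Y.-X. Zhang and J.-L. Chen, "Exact POVM steering bound for high-dimensional Werner states," arXiv:2612.03902, 2026.

[10] S. Popescu, "Bell's inequalities and density matrices: Revealing 'hidden' nonlocality," *Phys. Rev. Lett.*, vol. 74, p. 2619, 1995.

[11] N. Gisin, "Hidden quantum nonlocality revealed by local filters," *Phys. Lett. A*, vol. 210, p. 151, 1996.

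[12] F. Hirsch, M. T. Quintino, J. Bowles, and N. Brunner, "Genuine hidden quantum nonlocality," *Phys. Rev. Lett.*, vol. 111, 160402, 2013.

[13] S. Teufel, K. Berndl, D. Dürr, S. Goldstein, and N. Zanghì, "Locality and causality in hidden-variables models of quantum theory," *Phys. Rev. A*, vol. 56, p. 1217, 1997.

[14] R. Gallego, L. E. Würflinger, R. Chaves, A. Acín, and M. Navascués, "Nonlocality in sequential correlation scenarios," *New J. Phys.*, vol. 16, 033037, 2014.

[15] F. Hirsch, M. T. Quintino, J. Bowles, T. Vértesi, and N. Brunner, "Entanglement without hidden nonlocality," *New J. Phys.*, vol. 18, 113019, 2016.

[16] P. Dharmawansa, P. Dissanayake, and Y. Chen, "The eigenvectors of single-spiked complex Wishart matrices: Finite and asymptotic analyses," arXiv:2110.11996, 2021.

[17] D. Wang, "The largest eigenvalue of real symmetric, Hermitian and Hermitian self-dual random matrix models with rank one external source, part I," *J. Stat. Phys.*, vol. 146, pp. 719–761, 2012.

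[18] D. L. Burkholder, "A geometrical characterization of Banach spaces in which martingale difference sequences are unconditional," *Ann. Probab.*, vol. 9, pp. 997–1011, 1981.

[19] R. J. Aumann and S. Hart, "Bi-convexity and bi-martingales," *Israel J. Math.*, vol. 54, pp. 159–180, 1986.

[20] A. D. Ioffe, "Nonsmooth analysis: Differential calculus of nondifferentiable mappings," *Trans. Amer. Math. Soc.*, vol. 266, pp. 1–56, 1981.

[21] M. Horodecki and P. Horodecki, "Reduction criterion of separability and limits for a class of distillation protocols," *Phys. Rev. A*, vol. 59, p. 4206, 1999.

[22] D. Cavalcanti, A. Acín, N. Brunner, and T. Vértesi, "All quantum states useful for teleportation are nonlocal resources," *Phys. Rev. A*, vol. 87, 042104, 2013.
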